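\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title{Hilbert's 13th problem in H\"older classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A function of smoothness $r$ on $[0,1]^n$ is shown to be a superposition of Kolmogorov's form with Lipschitz inner functions and an outer function of any H\"older exponent $\gamma<\min\{1,r/n\}$. The bound $r/n$ cannot be increased. If deeper superpositions are allowed, then for any $0<\gamma<1$ every H\"older function is built from addition and $\gamma$-H\"older functions of one variable. The proof runs Kolmogorov's approximation procedure under exact vanishing conditions, as does Levin's work on $C_p[0,1]$.
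\bigskip
\\
{\bf Math. Subj. Class.:} 26B40, 41A30, 41A46.
\end{abstract}

\section{Introduction}\label{intro}

Functions are real-valued, $I=[0,1]$, $\|\cdot\|$ is the uniform norm and $\Lip$ is the Lipschitz constant. Let $r=k+\alpha$ with an integer $k\geq0$ and $0<\alpha\leq1$. By $H^r$ we denote the Banach space of functions whose derivatives of order $\leq k$ are bounded and whose derivatives of order $k$ are $\alpha$-H\"older. Its norm is $\|\cdot\|_r$.

For $J\subset\{1,\dots,n\}$ and $x,x'\in I^n$, let $\Delta_Jf(x,x')$ be the mixed difference of $f$ at $x$, taken from $x_p$ to $x'_p$ in each variable $p\in J$. In particular $\Delta_\emptyset f(x,x')=f(x)$. For $0<\beta\leq1$ the Banach space $M^\beta(I^n)$ consists of the functions such that
$$|\Delta_Jf(x,x')|\leq C\prod_{p\in J}|x_p-x'_p|^\beta\quad\mbox{for all }J,x,x',$$
and the norm is the least such $C$.

Hilbert's 13th problem asks whether functions of several variables can be composed of functions of fewer variables. The answer depends on the regularity required of the latter. For continuous functions it was given by Arnold \cite{arnold} and Kolmogorov \cite{kolmogorov}: there are fixed continuous inner functions $\phi_{qp}$ such that every continuous $f$ on $I^n$ is of the form
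\begin{equation}\label{form}
f(x)=\sum_{q=1}^m g\Big(\sum_{p=1}^n\phi_{qp}(x_p)\Big)
\end{equation}
with $m=2n+1$ and a continuous outer function $g$. (The reduction to a single outer function is due to Lorentz \cite{lorentz}.) On the other hand, Vitushkin \cite{vitushkin} proved that if $r,s\geq1$ and $n/r>k/s$, then some function of $n$ variables of smoothness $r$ is not a superposition of functions of $k$ variables of smoothness $s$. See \cite{survey} for a survey.

This paper deals with the range $0<s<1$ lying between these two theorems. There the inner functions are well understood. They can be taken H\"older \cite{lorentz}, \cite{sprecher} and even Lipschitz \cite{fridman}, \cite{kahane}, but not continuously differentiable \cite{v-h}. For the outer function, as far as we know, no positive H\"older exponent has been obtained, even when $f$ is real analytic and $m$ is unrestricted. The irregularity of (\ref{form}) underlies the well-known objection \cite{g-p} to its use, and in \cite{m-y}, \cite{l-s} the regularity of $g$ has to be imposed as a hypothesis on $f$. The closest result known to us is that of Schmidt-Hieber \cite{s-h}. For $f\in H^r$, $r\leq1$, he gets an outer function of exponent $r\log2/(n\log3)$, but his inner functions are discontinuous. A theorem relating the smoothness of the functions in a superposition to its depth was asked for in \cite{kan}.

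The following two theorems are proved in Sections \ref{several} and \ref{one}.

\begin{theorem}\label{outer}
Let $0<\gamma<\beta\leq1$. There are an integer $m$, Lipschitz functions $\phi_{qp}$ on $I$ and a bounded linear operator $f\mapsto g$ from $M^\beta(I^n)$ to $H^\gamma(\R)$ such that {\rm(\ref{form})} holds for every $f\in M^\beta(I^n)$.
\end{theorem}

\begin{theorem}\label{factor}
Let $0<\gamma,\eta<1$ and $\gamma\eta<\beta\leq1$. Then every $f\in H^\beta(I)$ is a finite sum of compositions $g\circ h$ with $g\in H^\gamma(\R)$ and $h\in H^\eta(I)$.
\end{theorem}

Fix $0<\gamma<1$. Let $\cS_0$ be the set of sums $\sum_p\phi_p(x_p)$ with Lipschitz $\phi_p$. For $d\geq1$ let $\cS_d$ be the set of finite sums of compositions $g\circ u$ with $g\in H^\gamma(\R)$ and $u\in\cS_{d-1}$. These sets increase, and their union consists of all finite superpositions of addition and $\gamma$-H\"older functions of one variable.

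If $u\in\cS_0$ and $g$ is H\"older of exponent $\gamma_1>\gamma^d$ on the range of $u$, then $g\circ u\in\cS_d$. This is clear for $d=1$. For $d>1$ it follows by induction, on applying Theorem \ref{factor} to $g$ with $\gamma^{d-1}<\eta<\min\{1,\gamma_1/\gamma\}$. Moreover, $H^r(I^n)$ embeds in $M^\beta(I^n)$ for $\beta=\min\{1,r/n\}$, see \ref{inclusion}. Together with Theorem \ref{outer} this proves part (a) of our main result. Part (b) is the classical entropy argument, which is carried out in \ref{entropy}.

\begin{theorem}\label{main}
Let $0<\gamma<1$, $r>0$ and $d\geq1$.

{\rm(a)} If $\gamma^d<r/n$ then $H^r(I^n)\subset\cS_d$.

{\rm(b)} If $\gamma^d>r/n$ then $H^r(I^n)\not\subset\cS_d$.

\noindent In particular, a function on $I^n$ is a finite superposition of addition and $\gamma$-H\"older functions of one variable if and only if it is H\"older of some positive exponent.
\end{theorem}

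Thus the conclusion of Vitushkin's theorem fails for every $s<1$ once addition is available. For $d=1$ we see that every $C^n$ function, and so every analytic one, has the form (\ref{form}) with Lipschitz inner functions and an outer exponent as close to $1$ as we wish. Note that our $m$ depends on the exponents and is larger than $2n+1$, and that we do not decide the case $\gamma^d=r/n$.

Our approach has a parallel in Levin's paper \cite{levin}. Levin treats a superposition formula as a linear transformation and controls it in a topology other than the uniform one, in his case the pointwise topology. He does so by building exact vanishing conditions into every step of Kolmogorov's approximation procedure. We use vanishing conditions of another kind for H\"older norms.

The vanishing that we need has the following origin. At each step of the procedure the outer function is a table of values of $f$ on small cubes. In the gaps between the cubes the inner functions run through the table and create a rapidly oscillating error. In Section \ref{stairs} we arrange the terms of (\ref{form}) into second differences for which this error is exactly zero.

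Staircases on shifted families of intervals come from \cite{kolmogorov}. The expansion in \ref{approx-several} is of Smolyak's type \cite{smolyak}, the change of variable in \ref{proof-outer} is Kahane's \cite{kahane}, and scales growing by a fixed power are customary in iterations of Nash's type. Section \ref{problems} lists the questions left open.

\section{Staircases}\label{stairs}

A curve is a continuous map from $I$ to $\R^3$, where $\R^3$ has the maximum norm. It is called monotone if its three coordinates are non-decreasing. We will often use the inequality
\begin{equation}\label{interp}
\|u\|_\eta\leq\|u\|+(2\|u\|)^{1-\eta}(\Lip u)^\eta,\qquad0<\eta<1,
\end{equation}
where $\|u\|_\eta$ is the sum of $\|u\|$ and the H\"older constant.

\subsection{Gaps and staircases}

Fix a period $0<P\leq1$ and a type $c\in\{0,1,2\}$. The intervals $[lP,(l+1)P]$ with $l\equiv c\pmod3$ are called gaps. Each gap is divided into a left, a middle and a right third. Let $\chi_c$ be the continuous function which is $1$ outside the gaps, $0$ on the middle thirds and linear on the other thirds. Then $\Lip\chi_c=3/P$.

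A curve is called {\em admissible} if its second coordinate vanishes on the gaps and its third coordinate vanishes on the middle thirds.

A curve is called a {\em staircase} if its first and third coordinates lie in $P\Z$ outside the interiors of the left thirds, and its second coordinate lies in $P\Z$ outside the interiors of the middle thirds. A difference of two staircases is a staircase.

For every curve $y$ with $\Lip y\leq\Lambda$, $\Lambda\geq1$, there is a staircase $Sy$ such that
\begin{equation}\label{stair}
\|Sy-y\|\leq4\Lambda P,\qquad\Lip Sy\leq12\Lambda,
\end{equation}
and $Sy$ is monotone if $y$ is. Indeed, let $u$ be a coordinate of $y$, extended to $\R$ by constants. Let $[x_l,x_l+P/3]$, with $x_{l+1}=x_l+3P$, be the thirds on which this coordinate may leave $P\Z$. Replace $u$ by the continuous function which equals $P\lfloor u(x_{l+1})/P\rfloor$ on $[x_l+P/3,x_{l+1}]$ and is linear on $[x_l,x_l+P/3]$. On $[x_l,x_{l+1}]$ its values lie between the roundings of $u(x_l)$ and $u(x_{l+1})$. These differ from each other, and from every value of $u$ on that interval, by at most $3\Lambda P+P$. This gives (\ref{stair}), and monotonicity is clearly preserved.

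\subsection{The induced transformation}

For $b=(b_1,b_2,b_3)\in\R^3$ and a function $g$ on $\R$ put
$$(T_bg)(\xi)=g(\xi+b_1)-g(\xi+b_1+b_2)-g(\xi+b_1+b_3)+g(\xi+b_1+b_2+b_3).$$
The transformation induced by an $n$-tuple of curves $z=(z_1,\dots,z_n)$ is
$$(L_zg)(x)=(T_{z_1(x_1)}\cdots T_{z_n(x_n)}g)(0),\qquad x\in I^n.$$
It is a sum of $4^n$ terms $\pm g(\sum_p\phi_p(x_p))$, where each $\phi_p$ is a sum of some coordinates of $z_p$. Both theorems rest on the following property.

\medskip
$(*)$ {\em Suppose that for every $p$ the curve $v_p$ is admissible and $z_p-v_p$ is a staircase, both for the period $P$ and a type $c_p$. Then $L_zg=L_vg$ for every $P$-periodic function $g$.}
\medskip

The operators $T_b$ preserve $P$-periodicity. Hence it suffices to show that $T_{z_p(x)}g=T_{v_p(x)}g$ for every $x\in I$ and every $P$-periodic $g$. Note that $T_bg$ depends only on $b$ modulo $P\Z^3$, and that $T_bg=0$ if $b_2\in P\Z$ or $b_3\in P\Z$.

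If $x$ is outside the gaps, then $z_p(x)-v_p(x)\in P\Z^3$ and we are done. Let $x$ be in a gap. Then $T_{v_p(x)}g=0$. If $x$ is in the left or the right third, the second coordinate of $z_p(x)$ is in $P\Z$. If $x$ is in the middle third, the third coordinate of $z_p(x)$ is in $P\Z$. In both cases $T_{z_p(x)}g=0$, and $(*)$ is proved.

\section{Functions of several variables}\label{several}

\subsection{Tables}\label{tables}

Let $P=2^{-\ell}$ with an integer $\ell\geq1$. For integers $i\geq\ell$ and $0\leq k\leq2^i$ consider the hat function $\lambda_{i,k}(x)=\max\{0,1-|2^ix-k|\}$. Its support lies in two consecutive intervals $[lP,(l+1)P]$, so it vanishes on all the gaps of some type. Let $c$ be the least such type. The pair $(c,\,k\bmod3)$ is called the colour of $\lambda_{i,k}$.

Fix integers $i_1,\dots,i_n\geq\ell$ and, for every $p$, one of the nine colours, with first entry $c_p$. Let $K_p$ be the set of all $k$ such that $\lambda_{i_p,k}$ has this colour, and let $K=K_1\times\dots\times K_n$. Put
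$$w_p=P\prod_{p'\leq p}2^{-i_{p'}-2},\qquad w=w_n.$$
We will construct curves $v_p$, admissible for $P$ and $c_p$, such that
\begin{equation}\label{small}
\|v_p\|\leq P,\qquad\Lip v_p\leq P.
\end{equation}
For every function $F(x)=\sum_{k\in K}F_k\prod_p\lambda_{i_p,k_p}(x_p)$ we will also construct a smooth $P$-periodic function $g$, the table of $F$. It depends linearly on $F$ and satisfies
\begin{equation}\label{table}
L_vg=F,\qquad\|g^{(j)}\|\leq C_n\|F\|w^{-j}\quad(0\leq j\leq n+1).
\end{equation}

\noindent{\bf The curves.} Let $A_p$ be the continuous function which equals $kw_p$ where $|2^{i_p}x-k|\leq1$, for all integers $k$ in the chosen residue class, and which is linear in between. Define
$$v_p=\Big(A_p,\ \frac{w}{4n}\sum_{k\in K_p}\lambda_{i_p,k},\ w_p\chi_{c_p}\Big).$$
This curve is admissible. We have $|A_p|\leq(2^{i_p}+1)w_p$ on $I$, and the slopes of the three coordinates are at most $3\cdot2^{i_p}w_p$, $2^{i_p}w$ and $3w_p/P$. Since $w\leq w_p\leq2^{-i_p-2}P\leq P^2/4$, we get (\ref{small}).

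\medskip\noindent{\bf The table.} Call $\sum_pk_pw_p$ the address of $k\in\Z^n$. The addresses of the vectors with $0\leq k_p<2^{i_p+2}$ are distinct multiples of $w$ in $[0,P)$. Fix a smooth function $\theta$ supported in $(-1/2,1/2)$ with $\theta(\xi)=(-4n\xi)^n/n!$ on $[0,1/4]$. Define
$$g(\xi)=\sum_{k\in K}\sum_{l\in\Z}F_k\,\theta\Big(\frac{\xi-\sum_pk_pw_p-lP}{w}\Big).$$
The terms have disjoint supports and the $F_k$ are values of $F$. This gives the estimates in (\ref{table}).

Let $x\in I^n$. If for some $p$ all $\lambda_{i_p,k}$ with $k\in K_p$ vanish at $x_p$, then $(L_vg)(x)=0=F(x)$. Otherwise there is a unique $k\in K$ such that $\mu_p=\lambda_{i_p,k_p}(x_p)>0$ for all $p$. Then $v_p(x_p)=(k_pw_p,\,w\mu_p/(4n),\,w_p)$ and
$$(L_vg)(x)=\sum_{e,e'\in\{0,1\}^n}(-1)^{|e|+|e'|}\,g\Big(\sum_p(k_p+e_p)w_p+\frac{w}{4n}\sum_pe'_p\mu_p\Big),$$
where $|e|$ is the sum of the entries of $e$. The argument of $g$ is within $w/4$ of the address of $k+e$. For $e\neq0$ we have $k+e\notin K$, so these terms vanish. By the polarization identity the remaining terms add up to
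$$F_k\,\frac1{n!}\sum_{e'}(-1)^{n-|e'|}\Big(\sum_pe'_p\mu_p\Big)^n=F_k\prod_p\mu_p=F(x).$$

\subsection{An approximation procedure}\label{approx-several}

Let $0<\gamma<\beta\leq1$ and fix $\gamma<\sigma<\alpha<\beta$. Choose a positive integer $N$ and $\rho>1$, and then a positive integer $Q$, such that
\begin{equation}\label{param}
\gamma\rho(N+n+1)<\sigma N,\qquad(1-\alpha)\rho^Q\geq4B,\quad\mbox{where }B=(n+1)(N+n+1).
\end{equation}
Let $\ell_0$ be a large integer, to be chosen at the end. The constants $C$ in this subsection do not depend on $\ell_0$. For $t\geq0$ put $\ell_t=\lceil\rho^t\ell_0\rceil$ and $P_t=2^{-\ell_t}$, and put $\ell_{-1}=0$. Let $f\in M^\alpha(I^n)$. In the estimates we assume that its norm is at most $1$.

\medskip\noindent{\bf Splitting the function.} Let $\Pi_j$ be piecewise linear interpolation at the points of $2^{-j}\Z\cap I$. Put $D_0=\Pi_0$ and $D_j=\Pi_j-\Pi_{j-1}$ for $j\geq1$. For a multi-index $j$ let $D_j=D_{j_1}\otimes\dots\otimes D_{j_n}$.

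The function $D_jf$ is multilinear on the cells of the grid with steps $2^{-j_p}$. Its value at a node is either zero or an average of mixed differences, taken with signs, with steps $2^{-j_p}$ in the variables for which $j_p\geq1$. Hence $\|D_jf\|\leq2^{-\alpha|j|}$. The sums of $D_jf$ over cubes of indices are the multilinear interpolants of $f$, so $f=\sum_jD_jf$.

We say that $j$ has level $t$ if $N\ell_{t-1}\leq|j|<N\ell_t$. Its shape is then the vector $a$ with $a_p=\lfloor j_p/\ell_t\rfloor+1$. Thus $a_p\geq1$, $|a|\leq N+n$ and $j_p\leq a_p\ell_t$. The sum of the $D_jf$ of level $t$ and shape $a$ is a linear combination of products of hat functions with $i_p=a_p\ell_t$, and the coefficients are its values at the nodes. Split it into $9^n$ parts according to the colours for the period $P_t$.

A {\em channel} $\kappa$ consists of a vector $a$ of positive integers with $|a|\leq N+n$, an $n$-tuple of colours and a residue class modulo $Q$. There are finitely many channels, and their number does not depend on $\ell_0$. Whenever $\kappa$ and $t$ appear together, $t$ belongs to the residue class of $\kappa$. We have obtained
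$$f=\sum_\kappa\sum_tF_{\kappa,t},\qquad\|F_{\kappa,t}\|\leq\sum_{|j|\geq N\ell_{t-1}}2^{-\alpha|j|}\leq C2^{-\sigma N\ell_{t-1}}.$$
Apply \ref{tables} to each $F_{\kappa,t}$. We get an $n$-tuple of curves $v_\kappa^t$ independent of $f$, and a table $g_{\kappa,t}$ linear in $f$. Here $1\geq w\geq2^{-(N+n+1)\ell_t-2n}$. So by (\ref{interp}) and (\ref{table}),
\begin{equation}\label{gbounds}
\|g_{\kappa,t}\|_\gamma\leq C2^{\gamma(N+n+1)\ell_t-\sigma N\ell_{t-1}},\qquad\max_{j\leq n+1}\|g_{\kappa,t}^{(j)}\|\leq C2^{B\ell_t}.
\end{equation}
For $t\geq1$ we have $\ell_t\leq\rho\ell_{t-1}+1$, so the first bound is summable in $t$ by (\ref{param}). Hence $R_\kappa f=\sum_tg_{\kappa,t}$ defines a bounded linear operator $R_\kappa:M^\alpha(I^n)\to H^\gamma(\R)$.

\medskip\noindent{\bf The inner curves.} Fix $\kappa$ and $p$, and write $v^t$ for the $p$-th curve of $v_\kappa^t$. Put $v_-^t(x)=(P_tx,P_tx,P_tx)$ and $v_+^t=v^t+v_-^t$. By (\ref{small}) both curves are monotone, with norms and Lipschitz constants at most $2P_t$. Set $z_\pm^t=0$ for $t<0$ and
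$$z_\pm^t=Sz_\pm^{t-Q}+v_\pm^t\quad\mbox{for }t\geq0,$$
where $S$ is taken for the period $P_t$ and the type $c_p$. By induction and (\ref{stair}) with $\Lambda=14^t$, these curves are monotone and
$$\Lip z_\pm^t\leq14^{t+1},\qquad\|z_\pm^t-z_\pm^{t-Q}\|\leq6\cdot14^tP_t.$$
Then (\ref{interp}) gives, for every $0<\eta<1$,
\begin{equation}\label{steps}
\|z_\pm^t-z_\pm^{t-Q}\|_\eta\leq21\cdot14^t\,2^{-(1-\eta)\ell_t}.
\end{equation}
Since $\ell_t\geq\rho^t$, the sum of these numbers is bounded independently of $\ell_0$. So the $z_\pm^t$ converge to monotone curves $z_\pm$ which belong to $H^\eta$ for every $\eta<1$.

As $p$ varies, the curves $z_+^t-z_-^t$ form an $n$-tuple $z_\kappa^t$, and the curves $z_+-z_-$ form an $n$-tuple $z_\kappa$. None of them depends on $f$. The curve $z_+^t-z_-^t-v^t$ is a staircase. Therefore $(*)$ and (\ref{table}) give
\begin{equation}\label{exact}
L_{z_\kappa^t}\,g_{\kappa,t}=F_{\kappa,t}.
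\end{equation}

\noindent{\bf The error.} Let $g$ be smooth, $G(x)=g(\sum_p\phi_p(x_p))$ and $d_p=\phi_p(x'_p)-\phi_p(x_p)$. Then
$$\Delta_JG(x,x')=\prod_{p\in J}d_p\int_{[0,1]^J}g^{(|J|)}\Big(\sum_{p=1}^n\phi_p(x_p)+\sum_{p\in J}\tau_pd_p\Big)\,d\tau.$$
Change every $\phi_p$ by at most $\epsilon$ in $H^\alpha$, staying in a fixed ball of $H^\alpha$. Each $d_p$ remains bounded by $C|x_p-x'_p|^\alpha$ and changes by at most $\epsilon|x_p-x'_p|^\alpha$. The argument of $g^{(|J|)}$ changes by at most $2n\epsilon$. So $G$ changes in $M^\alpha$ by at most $C\epsilon\max_{j\leq n+1}\|g^{(j)}\|$.

Apply this to the $4^n$ terms of the induced transformation. By (\ref{gbounds}), (\ref{steps}) and (\ref{exact}),
$$\|L_{z_\kappa}g_{\kappa,t}-F_{\kappa,t}\|_{M^\alpha}\leq C2^{B\ell_t}\sum_{s\geq t+Q}14^s\,2^{-(1-\alpha)\ell_s}.$$
For $s\geq t+Q$ we have $\ell_s\geq\rho^Q\ell_t/2$, and hence $B\ell_t\leq(1-\alpha)\ell_s/2$ by (\ref{param}). Define
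$$Ef=f-\sum_\kappa L_{z_\kappa}R_\kappa f.$$
Summing over $\kappa$ and $t$ we obtain
$$\|Ef\|_{M^\alpha}\leq C\sum_{s\geq0}(s+1)\,14^s\,2^{-(1-\alpha)\rho^s\ell_0/2}.$$
The right side tends to $0$ as $\ell_0\to\infty$. Fix $\ell_0$ for which it is at most $1/2$. Then $E$ is a linear operator on $M^\alpha(I^n)$ of norm at most $1/2$.

The error is now in the same class as $f$, and the procedure can be repeated with the same curves. Put $g_\kappa=\sum_{k\geq0}R_\kappa E^kf$. The operators $f\mapsto g_\kappa$ are linear and bounded from $M^\alpha(I^n)$ to $H^\gamma(\R)$, and
\begin{equation}\label{repr}
f=\sum_\kappa L_{z_\kappa}g_\kappa.
\end{equation}

\subsection{Proof of Theorem \ref{outer}}\label{proof-outer}

It remains to make the inner functions Lipschitz and to merge the outer functions.

Let $h_0(x)$ be $x$ plus the sum of all the coordinates of all the monotone curves $z_\pm$, over all $\kappa$ and $p$. Put $h=(h_0-h_0(0))/(h_0(1)-h_0(0))$. This is an increasing homeomorphism of $I$, and $h\in H^{\alpha/\beta}(I)$. An increment of any summand of $h_0$ is bounded by the corresponding increment of $h_0$. Hence every $z_\pm\circ h^{-1}$ is Lipschitz.

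For $f\in M^\beta(I^n)$ let $\tilde f(x)=f(h(x_1),\dots,h(x_n))$. The mixed differences of $\tilde f$ are mixed differences of $f$, so $f\mapsto\tilde f$ is a bounded linear operator into $M^\alpha(I^n)$. Apply (\ref{repr}) to $\tilde f$ and replace each $x_p$ by $h^{-1}(x_p)$. We get
$$f(x)=\sum_{q=1}^mg_q\Big(\sum_p\phi_{qp}(x_p)\Big),$$
where the $\phi_{qp}$ are Lipschitz and independent of $f$, and each $g_q$ is one of the $\pm g_\kappa$.

Let all the inner sums take values in $[-b,b]$, $b>0$. Take a Lipschitz function $\zeta$ equal to $1$ on $[-b,b]$ and to $0$ outside $[-2b,2b]$. Add $4bq$ to $\phi_{q1}$ and set $g(\xi)=\sum_q(\zeta g_q)(\xi-4bq)$. Then (\ref{form}) holds and $f\mapsto g$ is linear and bounded, as required.

\section{Functions of one variable}\label{one}

We now use $(*)$ with $n=1$ and with the roles exchanged. The outer functions are fixed, and the information about $f$ is stored in the curves.

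\subsection{An approximation procedure}\label{approx-one}

Let $\gamma,\eta,\beta$ and $f$ be as in Theorem \ref{factor}. We may assume that $\|f\|_\beta\leq1$. Extend $f$ to $\R$ by constants. Choose $\gamma<\gamma'<1$, $\eta<\eta'<1$, $\rho>1$, $\epsilon>0$ and a positive integer $Q$ such that
$$\rho\gamma'\eta'<\beta,\qquad\rho\gamma'<1-2\epsilon,\qquad\epsilon<1-\eta/\eta',\qquad\epsilon\eta'\rho^Q\geq1.$$
For a small $P_0>0$ and $t\in\Z$ put
$$P_t=P_0^{\rho^t},\qquad a_t=P_t^{\gamma'},\qquad\delta_t=P_t^{1/\eta'}.$$
Then $1/P_{t-Q}\leq1/\delta_{t-Q}\leq P_t^{-\epsilon}$. Let $C_0$ be the absolute constant in (\ref{error}) below. By the choice of the exponents we can take $P_0$ so small that $8\sum_{t\geq1}a_t\leq1$ and, for all $t\geq1$,
\begin{equation}\label{choice}
4\delta_{t-1}^\beta\leq a_t,\qquad24\frac{P_{t-Q}}{\delta_{t-Q}}\leq\frac{P_t}{\delta_t},\qquad2C_0P_t^{1-2\epsilon}\leq a_{t+1}.
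\end{equation}

Let $f_t(x)$ be the mean of $f$ over $[x,x+\delta_t]$. Then $\|f-f_t\|\leq\delta_t^\beta$ and $\Lip f_t\leq\delta_t^{\beta-1}$. So for $t\geq1$,
\begin{equation}\label{means}
\|f_t-f_{t-1}\|\leq a_t/2,\qquad\Lip(f_t-f_{t-1})\leq a_t/(2\delta_t).
\end{equation}
Let $\omega$ be the $1$-periodic function equal to $8\xi^2$ on $[-1/2,1/2]$, and put $g_t(\xi)=a_t\omega(\xi/P_t)$. Set $G_t=0$ for $t\leq0$ and $G_t=G_{t-Q}+g_t$ for $t\geq1$. Since $\Lip g_s=8a_s/P_s$, we have $\Lip G_{t-Q}\leq1/P_{t-Q}\leq P_t^{-\epsilon}$.

We construct by induction curves $z_c^t$, $c\in\{0,1,2\}$, and functions $e_t$ on $I$ such that
\begin{equation}\label{hyp}
\Lip z_c^t\leq2P_t/\delta_t,\qquad\|e_t\|\leq a_{t+1}/2,\qquad\Lip e_t\leq a_{t+1}/(2\delta_{t+1}).
\end{equation}
Start with $z_c^t=0$ for $t\leq0$ and $e_0=0$. Let $t\geq1$ and put
$$u_t=f_t-f_{t-1}-e_{t-1}.$$
By (\ref{means}) and (\ref{hyp}), $\|u_t\|\leq a_t$ and $\Lip u_t\leq a_t/\delta_t$.

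We work with the period $P_t$. Let $\psi_c(x)$ be the sum of $\max\{0,1-|x/P_t-l|\}$ over $l\equiv c+2\pmod3$. Then $\psi_0+\psi_1+\psi_2=1$, $\Lip\psi_c\leq1/P_t$, and $\psi_c$ vanishes on the gaps of type $c$. The curve
$$v_c=\frac{P_t}4\Big(0,\ \frac{u_t\psi_c}{a_t},\ \chi_c\Big)$$
is admissible for the type $c$, with $\|v_c\|\leq P_t/4$ and $\Lip v_c\leq P_t/\delta_t$. For $b=(0,b_2,b_3)$ with $|b_2|,|b_3|\leq P_t/4$ we have $(T_bg_t)(0)=16a_tb_2b_3/P_t^2$. Hence $L_{v_c}g_t=u_t\psi_c\chi_c=u_t\psi_c$.

Define $z_c^t=Sz_c^{t-Q}+v_c$, where $S$ is taken for the period $P_t$ and the type $c$. By $(*)$,
\begin{equation}\label{output}
\sum_cL_{z_c^t}\,g_t=u_t.
\end{equation}
Use (\ref{stair}) with $\Lambda=2P_{t-Q}/\delta_{t-Q}\leq2P_t^{-\epsilon}$. Together with (\ref{choice}) it gives the first inequality of (\ref{hyp}), and also
\begin{equation}\label{move}
\|z_c^t-z_c^{t-Q}\|\leq9P_t^{1-\epsilon}.
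\end{equation}
Finally, let $e_t$ be the effect of this change of the curves on the earlier outer functions:
$$e_t=\sum_c\big(L_{z_c^t}-L_{z_c^{t-Q}}\big)G_{t-Q}.$$
From (\ref{move}) and the Lipschitz bounds for $G_{t-Q}$, $z_c^t$ and $z_c^{t-Q}$ we get, with an absolute constant $C_0$,
\begin{equation}\label{error}
\|e_t\|\leq C_0P_t^{1-2\epsilon},\qquad\Lip e_t\leq C_0P_t^{1-\epsilon}/\delta_t.
\end{equation}
Since $\delta_{t+1}\leq\delta_t$, the other two inequalities of (\ref{hyp}) follow from (\ref{choice}). This completes the induction.

\subsection{Proof of Theorem \ref{factor}}

Put $F_t=\sum_cL_{z_c^t}G_t$, so that $F_t=0$ for $t\leq0$. For $t\geq1$, (\ref{output}) gives
$$F_t-F_{t-Q}=u_t+e_t=(f_t+e_t)-(f_{t-1}+e_{t-1}).$$
Adding these equalities we obtain
\begin{equation}\label{telescope}
F_t+F_{t-1}+\dots+F_{t-Q+1}=f_t-f_0+e_t.
\end{equation}
The right side tends uniformly to $f-f_0$. By (\ref{interp}), (\ref{hyp}) and (\ref{move}),
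$$\|g_t\|_\gamma\leq CP_t^{\gamma'-\gamma},\qquad\|z_c^t-z_c^{t-Q}\|_\eta\leq CP_t^{1-\epsilon-\eta/\eta'},$$
and both exponents are positive. So along each residue class modulo $Q$, the functions $G_t$ converge in $H^\gamma(\R)$ and the curves $z_c^t$ converge in $H^\eta$.

Passing to the limit in (\ref{telescope}) writes $f-f_0$ as a sum of $12Q$ compositions of the required kind. The Lipschitz function $f_0$ is one more such composition, with $h(x)=x$. This proves the theorem.

\section{H\"older classes and entropy}

Here we supply the two standard facts used for Theorem \ref{main}.

\subsection{Mixed differences}\label{inclusion}

We show that $H^r(I^n)$ embeds continuously in $M^\beta(I^n)$ for $\beta=\min\{1,r/n\}$. We may assume that $r\leq n$. Write $r=k+\alpha$ as in Section \ref{intro} and let $\|f\|_r\leq1$.

Let $|J|=s$, and let $0<h_1\leq\dots\leq h_s\leq1$ be the steps of $\Delta_Jf$. If $s\leq k$, then $|\Delta_Jf|\leq Ch_1\cdots h_s\leq C(h_1\cdots h_s)^{r/n}$. If $s>k$, write the differences with the $k$ smallest steps as an integral of a derivative of order $k$, and use the H\"older condition for the next step. This gives
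$$|\Delta_Jf|\leq Ch_1\cdots h_kh_{k+1}^\alpha\leq C(h_1\cdots h_s)^{r/s}\leq C(h_1\cdots h_s)^{r/n}.$$
The middle step is Chebyshev's sum inequality: the exponents $1,\dots,1,\alpha,0,\dots,0$ are non-increasing with sum $r$, while the numbers $\log h_i$ are non-decreasing.

\subsection{Proof of Theorem \ref{main}(b)}\label{entropy}

We use two estimates of Kolmogorov and Tikhomirov \cite{k-t}, valid for small $\epsilon$. For $0<\alpha\leq1$, a ball of $H^\alpha$ on a bounded interval is covered by $\exp(C\epsilon^{-1/\alpha})$ sets of uniform diameter at most $\epsilon$. A ball of $H^r(I^n)$ cannot be covered by fewer than $\exp(c\epsilon^{-n/r})$ such sets, where $c>0$.

Let $Y_b$ be the set of elements of $\cS_d$ that can be written with at most $b$ occurrences of functions of one variable, each of norm at most $b$. The norm is that of $H^1$ in layer $0$ and that of $H^\gamma$ in the layers $1,\dots,d$. Then $\cS_d=\bigcup_bY_b$. For a fixed $b$ there are finitely many schemes of superposition, and all intermediate values lie in $[-b^2,b^2]$.

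Let $\delta$ be small. Suppose that in two superpositions with the same scheme the functions of layer $j$ differ by at most $\delta^{\gamma^j}$, on $I$ for $j=0$ and on $[-b^2,b^2]$ for $j\geq1$. By induction on $j$, the outputs of layer $j$ differ by at most $C\delta^{\gamma^j}$. To this accuracy there are at most $\exp(C/\delta)$ choices for each function. Hence $Y_b$, and also its uniform closure $\overline{Y_b}$, is covered by $\exp(C\epsilon^{-1/\gamma^d})$ sets of diameter at most $\epsilon$.

Since $1/\gamma^d<n/r$, the closed subset $\overline{Y_b}\cap H^r(I^n)$ of $H^r(I^n)$ contains no ball. By Baire's theorem these subsets do not cover $H^r(I^n)$.

\section{Problems}\label{problems}

The cancellation $(*)$ costs $4^n$ terms in each channel, whereas Kolmogorov's theorem needs only $2n+1$ terms in all.

\begin{problem}
Does every Lipschitz function on $I^n$ have the form {\rm(\ref{form})} with $m=2n+1$ and with H\"older inner and outer functions?
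\end{problem}

Theorem \ref{main} locates the critical exponent but says nothing at that exponent. The simplest case is the following.

\begin{problem}
Does every Lipschitz function on $I^2$ have the form {\rm(\ref{form})} with Lipschitz inner functions and $g\in H^{1/2}(\R)$?
\end{problem}

For a smooth function the number of our channels grows without bound as $\gamma\to1$. So the construction gives no single representation which serves all $\gamma<1$.

\begin{problem}
Is every $C^\infty$ function on $I^n$ a finite superposition of addition and functions of one variable belonging to $\bigcap_{\gamma<1}H^\gamma(\R)$?
\end{problem}

\end{document}
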